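\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\maxcut}{\mathrm{maxcut}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathcal{B}}

\begin{document}

\title{Hidden permutations and undecidability in large-girth graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $d\geq 3$ and let $\varphi$ be a local optimization problem. We prove that it is undecidable whether the optimum of $\varphi$ is at least the maximum cut on all $d$-regular graphs of large girth, even if any violation is promised to have a given linear size. For graphs of maximal degree $3$, no algorithm can approximate the large-girth optimum of a single local problem. It follows that the local-global limits of large-girth regular graphs cannot be described by any effective list of constraints. These results come from a transfer theorem, which reduces every local extremal problem on bounded degree graphs to one on graphs of arbitrarily large girth. The proof hides an arbitrary finite graph in the solution space of a locally tree-like system of linear equations, built from Hilbert modular forms modulo $13$.
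\end{abstract}

\section{Introduction}

Many graph parameters are optimal values of \emph{local problems}. The vertices are colored with a fixed number of colors, each vertex gets a score that depends on the colored ball of a fixed radius around it, and the total score is to be maximized. The independence number and the maximum cut are the standard examples.

On $d$-regular graphs of large girth, lower bounds for such parameters usually come from randomized local algorithms, and they are tested against random regular graphs. Hatami, Lov\'asz and Szegedy \cite{HLS} organized these questions into the theory of local-global limits. Backhausz, Szegedy and Vir\'ag \cite{BSV} determined the closure of the set of correlation sequences that local algorithms can produce. Later work studied entropy constraints \cite{BS} and showed that local algorithms are not optimal on random regular graphs of large degree \cite{GS,RV}. Behind this line of research is the problem of describing what holds in \emph{every} graph of large girth. Locally these graphs are all the same tree, so one may hope for an answer as explicit as the one in \cite{BSV}.

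We show that no such answer exists. For every $d\geq3$ it is undecidable whether an inequality between two local parameters holds on all $d$-regular graphs of large girth. This remains true if one of the two parameters is the maximum cut and an error linear in the number of vertices is allowed. If the degrees are only bounded by $3$, then already the large-girth optimum of a single local problem cannot be approximated. The reason is a general one: every local extremal problem on bounded degree graphs, with all their short cycles, can be translated into a problem on graphs of arbitrarily large girth.

Undecidability is known for other parts of graph limit theory. Hatami and Norine \cite{HN} proved it for dense graphs, and Cs\'oka \cite{Cs} for neighborhood statistics of bounded degree graphs. The refutation of the Aldous--Lyons conjecture by Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV} shows that neighborhood statistics cannot even be optimized approximately (see also \cite{LTV}). Their theorem is our source of undecidability. These results encode computation in short cycles, and so they say nothing about large girth. Subdividing the edges does not help, since reaching girth $g$ in this way dilutes the effect by a factor of order $g$. Our task is to let the girth tend to infinity at a cost that does not depend on the girth.

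The proof uses linear algebra in positive characteristic. We first construct bounded degree linear systems of arbitrarily large girth that force a linear number of equalities between far apart variables. Such an equality acts as an edge that cannot be seen in any bounded neighborhood. The systems live on arithmetic quotients of a tree, similar to the Ramanujan graphs of \cite{LPS}. In coding terms they are Tanner codes of positive rate whose local codes have rate below $1/2$. Kopparty and Tamo \cite{KT} obtained codes with this property by a different construction, and codes made of differential forms on arithmetic surfaces appear in \cite[Section 5]{DELLM}. Here it is essential that the degree is fixed while the girth is unbounded. We then show that a local problem can test whether an arbitrary linear system defines hidden edges, and can evaluate a given problem on the hidden graph.

The last section interprets the results in terms of graphings and says what remains open. In particular, we do not determine the extremal value of any classical parameter such as the independence ratio.

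\section{Local problems and large girth}

All graphs are finite and simple unless stated otherwise, and $|G|$ is the number of vertices. A graph is \emph{subcubic} if its maximal degree is at most $3$.

\begin{definition}
A \emph{local problem} $\varphi$ on graphs of maximal degree at most $d$ consists of a finite set $\Sigma$ of colors, a radius $r$, and a rational valued function on the isomorphism types of rooted $\Sigma$-colored balls of radius $r$. We put
\[
\OPT_\varphi(G)=\max_{\sigma:V(G)\to\Sigma}\ \sum_{v\in V(G)}\varphi(G,\sigma,v),
\]
where $\varphi(G,\sigma,v)$ is the value of the function on the colored ball around $v$.
\end{definition}

Note that $\OPT_\varphi$ is additive over disjoint unions. The number of edges in a maximum cut, denoted by $\maxcut(G)$, is a parameter of this form. Our main results are the following.

\begin{theorem}\label{regular}
Let $d\geq3$. There is an algorithm that assigns to every Turing machine $M$ a local problem $\varphi$ and a rational number $c>0$ with the following properties.
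\begin{enumerate}
\item[(a)] If $M$ does not halt, then $\OPT_\varphi(G)\geq\maxcut(G)$ for every $d$-regular graph $G$.
\item[(b)] If $M$ halts, then there are $d$-regular graphs $G$ of arbitrarily large girth such that
\[
\OPT_\varphi(G)\leq\maxcut(G)-c|G|.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{subcubic}
There is an algorithm that assigns to every Turing machine $M$ a local problem $\psi$ with the following properties. If $M$ does not halt, then $\OPT_\psi(G)\geq0$ for every subcubic graph $G$. If $M$ halts, then there are subcubic graphs $G$ of arbitrarily large girth with $\OPT_\psi(G)\leq-|G|$. In particular, no algorithm approximates
\[
\lim_{g\to\infty}\ \inf\Bigl\{\frac{\OPT_\psi(G)}{|G|}\ :\ G\text{ is subcubic and has girth at least }g\Bigr\}
\]
within $1/3$ for all $\psi$.
\end{theorem}

Both theorems rest on a reduction that is most conveniently stated for permutations.

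\begin{definition}
A \emph{permutation system} $H$ is a finite set $P$ with permutations $\pi_1,\dots,\pi_m$. We write $|H|=|P|$. The free group with generators $s_1,\dots,s_m$ acts on $P$ by $s_iv=\pi_i(v)$. Let $\BB$ be the set of words of length at most $r$, where $r\geq1$. For $v\in P$ and $w,w'\in\BB$ we write $w\sim_vw'$ if $wv=w'v$. A \emph{local problem} $\theta$ on permutation systems is given by $m$, $r$, a finite set $\Sigma$ and a rational valued function $t$, and
\[
\OPT_\theta(H)=\max_{\sigma:P\to\Sigma}\ \sum_{v\in P}t\bigl(\sim_v,(\sigma(wv))_{w\in\BB}\bigr).
\]
\end{definition}

Local problems on graphs of maximal degree at most $d$ are special cases. Indeed, a permutation system defines such a graph if we take the edges $\{v,\pi_iv\}$ with $v\ne\pi_iv$ and delete the edges at vertices of degree larger than $d$. By Vizing's theorem every graph arises in this way with $m=d+1$.

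\begin{theorem}[Transfer theorem]\label{transfer}
There is an algorithm that assigns to every local problem $\theta$ on permutation systems a local problem $\psi$ on subcubic graphs with the following properties.
\begin{enumerate}
\item[(a)] If $\OPT_\theta(H)\geq0$ for every $H$, then $\OPT_\psi(G)\geq0$ for every subcubic graph $G$.
\item[(b)] If $\OPT_\theta(H)\leq-|H|$ for some nonempty $H$, then there are subcubic graphs $G$ of arbitrarily large girth with $\OPT_\psi(G)\leq-|G|$.
\end{enumerate}
\end{theorem}

In a subgroup test of \cite{BCLV}, the probability of accepting the stabilizer of $v$ is a function of $\sim_v$. So such a test is a local problem with a single color. In this language the main theorem of \cite[Section 7]{BCLV} and \cite{BCV} reads as follows.

\begin{theorem}[Bowen, Chapman, Lubotzky, Vidick]\label{AL}
From a Turing machine $M$ one can compute a rational $\lambda>0$ and a local problem $\theta$ on permutation systems, with a single color, such that $\sup_H\OPT_\theta(H)/|H|$ is $1$ if $M$ halts and is at most $1-\lambda$ otherwise.
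\end{theorem}

\begin{proof}[Proof of Theorem \ref{subcubic}]
Replace the score $t$ of Theorem \ref{AL} by $2(1-\lambda-t)/\lambda$. The new problem satisfies the hypothesis of Theorem \ref{transfer}(a) if $M$ does not halt, and that of Theorem \ref{transfer}(b) if $M$ halts.
\end{proof}

The next two sections prepare for the proof of Theorem \ref{transfer}, which is given in Section \ref{networks}. Theorem \ref{regular} is proved in Section \ref{regulargraphs}. A few absolute constants will appear on the way; they are built into the algorithms.

\section{Linear systems on supersingular graphs}

Let $W$ be a graph and $\FF$ a field. Suppose that for each vertex $v$ we are given a subspace $C_v\leq\FF^{E(v)}$, where $E(v)$ is the set of edges at $v$. A \emph{solution} is a vector $x\in\FF^{E(W)}$ whose restriction to $E(v)$ is in $C_v$ for every $v$. To \emph{cut} an edge $e$ means to replace $x_e$ by two variables $x_e^-$ and $x_e^+$, one for each end of $e$.

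\begin{lemma}\label{wires}
There is a finite field $\FF$ with the following property. For every $g$ there are a $170$-regular graph $W$ of girth at least $g$, subspaces $C_v\leq\FF^{E(v)}$, and a set $D$ of at least $|W|/3$ edges, such that after cutting all edges of $D$ the projection of the solution space to the variables $(x_e^-,x_e^+)_{e\in D}$ is exactly
\[
\{x_e^-=x_e^+\text{ for all }e\in D\}.
\]
\end{lemma}

Thus the two ends of a cut edge, which are at distance at least $g-1$, are still forced to carry the same value, and these values are otherwise free.

We recall the facts that we need on Hilbert modular surfaces. Let $L=\mathbb Q(\sqrt5)$ and $p=13$. Then $p$ is inert in $L$ and $p^2+1=170$. Let $K_j\leq{\rm GL}_2(\widehat{\mathcal O}_L)$ be the principal congruence subgroup of level $3^j$, where $j\geq j_0$ and $j_0$ is large. Let $X_j$ be the fiber over $\overline\FF_p$ of the Hilbert modular scheme of level $K_j$, and let $Y_j\subset X_j$ be the supersingular locus. Let $B$ be the quaternion algebra over $L$ that is ramified exactly at the two infinite places, and put $S_j=B^\times\backslash(B\otimes\mathbb A_f)^\times/K_j$.

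\begin{enumerate}
\item[(H1)] The surfaces $X_j$ are smooth and quasi-projective. The maps $X_j\to X_{j_0}$ are finite \'etale, and $Y_j$ is the preimage of $Y_{j_0}$. Since $L$ has narrow class number $1$, the group ${\rm GL}_2(\mathcal O_L/3^j)$ permutes the $h_j$ connected components of $X_j$ transitively, preserving $Y_j$. (See \cite{Ra,TX1}.)

\item[(H2)] The curve $Y_j$ is a union of $2|S_j|$ projective lines. Each has self-intersection $-2p$ and meets the others transversally in $p^2+1$ points, and each of these \emph{nodes} lies on exactly two lines. The \emph{dual graph} has the lines as vertices and the nodes as edges. It is a disjoint union of quotients of the Bruhat--Tits tree of ${\rm PGL}_2(L_p)$ by groups $\Gamma\leq B^\times$ that lie, away from $p$, in a conjugate of $K_j$. (See \cite{BG,TX1} and the introduction of \cite{TX2}.)

\item[(H3)] We have $\dim H^0(X_j,\Omega^2)\geq|S_j|-h_j$. Indeed, cusp forms of weight $(2,2)$ are holomorphic $2$-forms on the complex fiber. By the Jacquet--Langlands correspondence \cite{JL} they form a space of dimension $|S_j|-h_j$. The module of $2$-forms on the integral model over $\mathbb Z_{(p)}$ is free of finite rank by the Koecher principle \cite{Ra}, and its reduction embeds in the space of $2$-forms on the special fiber.
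\end{enumerate}

\begin{proof}[Proof of Lemma \ref{wires}]
Let $X$ be a connected component of $X_j$. Let $W$ be the dual graph of $Y_j\cap X$, put $n=|W|$, and write $Y_v$ for the line corresponding to the vertex $v$. The graph $W$ has $85n$ edges.

We first check that the girth tends to infinity with $j$. Suppose that a noncentral $\gamma\in\Gamma$ moves some vertex of the tree by distance $\ell\geq0$. Put $u={\rm tr}(\gamma)^2/{\rm N}(\gamma)-4\in L$. Then $u\neq0$ because $B$ is a division algebra, and both conjugates of $u$ lie in $[-4,0]$ because $B$ is definite. Away from $p$ the number $u$ is integral, and it is divisible by $9^j$ since $\gamma\equiv1$ modulo $3^j$. At $p$ its valuation is at least $-\ell$. So $p^\ell u/9^j$ is a nonzero algebraic integer, which gives $4p^\ell\geq9^j$. Hence $\Gamma$ acts freely modulo its central elements, and $W$ has girth at least $g$ when $j$ is large.

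By (H1) and (H3) we have $\dim H^0(X,\Omega^2)\geq n/2-1\geq n/3$. By adjunction, $\Omega^2$ has degree $-2-Y_v^2=2p-2=24$ on each $Y_v$. Let $\omega$ be a nonzero $2$-form on $X$, and let $a_v$ be its order of vanishing along $Y_v$. Intersecting the divisor of $\omega$ with the complete curve $Y_v$ gives
\[
2p-2\ \geq\ -2p\,a_v+\sum_{u\sim v}a_u .
\]
Summing over $v$ we get $(2p-2)n\geq(p-1)^2\sum_va_v$, that is, $\sum_va_v\leq n/6$. So $\omega$ vanishes identically on at most $n/6$ lines, and it has at most $24$ zeros on each of the others. Therefore
\begin{equation}\label{zeros}
\omega\text{ vanishes at no more than }170n/6+24n<53n\text{ nodes.}
\end{equation}

Choose a basis vector of $\Omega^2$ at each node of $Y_{j_0}$ and pull these vectors back to $X$. Then sections of $\Omega^2$ can be evaluated at the nodes. Let $C_v$ be the space of evaluations of $H^0(Y_v,\Omega^2|_{Y_v})$ at the $170$ nodes of $Y_v$. It has dimension $25$. The projective line has no nontrivial connected \'etale covers, so $Y_v$ maps isomorphically onto a line of $Y_{j_0}$. Hence $C_v$ belongs to a finite list that does not depend on $j$, and all the spaces $C_v$ are defined over one finite field $\FF$. The assertion of the lemma is not affected by field extension, so we may verify it over $\overline\FF_p$.

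Solutions are the elements of $\bigoplus_vC_v$ that satisfy one linear equation for each edge, namely that its two ends carry the same value. The direct sum has dimension $25n$. So there is a set $E_0$ of at most $25n$ edges whose equations imply all the others. At least $60n$ edges are outside $E_0$. By \eqref{zeros}, evaluation at these edges is injective on $H^0(X,\Omega^2)$. Choose a set $D$ of edges outside $E_0$ on which evaluation is bijective. Then $|D|\geq n/3$.

After cutting $D$, the equations of $E_0$ are still present, so $x_e^-=x_e^+$ for all $e\in D$. Conversely, every $2$-form on $X$ gives a solution, and these solutions take arbitrary values on $D$.
\end{proof}

\section{Linear relations and permutations}

An arbitrary linear system need not define hidden edges. In this section we show that a few dimensions measure how far it is from doing so.

Let $P$ be a finite set. For $S\subseteq P$ we write $S^c=P\setminus S$, and $\FF^S$ for the space of vectors in $\FF^P$ supported on $S$. For a subspace $R\leq\FF^P\times\FF^P$ we put
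\[
R(S,T)=\dim\bigl(R\cap(\FF^S\times\FF^T)\bigr).
\]

\begin{definition}
The \emph{defect} of $R$ is
\begin{multline*}
\delta(R)=\max_{S,T\subseteq P}\bigl(|P|-R(S,T)-R(S,T^c)-R(S^c,T)-R(S^c,T^c)\bigr)\\
+4R(P,\emptyset)+4R(\emptyset,P).
\end{multline*}
\end{definition}

The \emph{graph of a permutation} $\pi$ is the space $R=\{(x,y):y_{\pi v}=x_v\text{ for all }v\}$. For this space $R(S,T)=|\pi S\cap T|$ and $\delta(R)=0$. The next lemma is a stable converse.

\begin{lemma}\label{stability}
There is an absolute constant $c_0$ such that for every $R$ there is a permutation $\pi$ of $P$ with
\[
\bigl|R(S,T)-|\pi S\cap T|\bigr|\leq c_0\,\delta(R)\qquad\text{for all }S,T\subseteq P.
\]
\end{lemma}

The last part of the proof is a case of Farah's theorem on approximate Boolean homomorphisms \cite{Fa}. We include an argument that follows the test for dictatorships in \cite{PRS}.

\begin{proof}
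Write $\delta=\delta(R)$. All implied constants are absolute.

\emph{From $R$ to an invertible map.} Put $a=R(P,\emptyset)+R(\emptyset,P)$. Let $R_0$ be a complement in $R$ of the $a$-dimensional space spanned by the elements of the form $(x,0)$ or $(0,y)$. Then $R_0$ is the graph of an injective map defined on a subspace. So $R_0$ is contained in the graph $R_1$ of an invertible map $A:\FF^P\to\FF^P$. Put $e=|P|-\dim R_0\geq0$. Taking $S=T=P$ in the definition gives $\delta\geq e+2a\geq0$. For all $S,T$ we have
\[
0\leq R(S,T)-R_0(S,T)\leq a,\qquad 0\leq R_1(S,T)-R_0(S,T)\leq e.
\]
Hence $|R(S,T)-R_1(S,T)|\leq\delta$, and
\[
R_1(S,T)+R_1(S,T^c)+R_1(S^c,T)+R_1(S^c,T^c)\geq|P|-\delta .
\]
The last two terms add up to at most $|S^c|$. So the space $V=A\FF^S$ satisfies
\begin{equation}\label{split}
\dim(V\cap\FF^T)+\dim(V\cap\FF^{T^c})\geq|S|-\delta\qquad\text{for all }T.
\end{equation}

\emph{From the map to a set function.} We use the metric $\dist(U,V)=\dim(U+V)-\dim(U\cap V)$ on subspaces. Dimension is $1$-Lipschitz in this metric, sum and intersection are $1$-Lipschitz in each variable, and $\dist(\FF^S,\FF^T)=|S\triangle T|$.

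Fix $S$, and let $\rho(T)=|S|-\dim(V\cap\FF^{T^c})$ be the dimension of the projection of $V$ to the coordinates in $T$. This is the rank function of a matroid. The matroid union theorem \cite[Section 11.3]{Ox} says that
\[
\max_T\bigl(\rho(T)+\rho(T^c)\bigr)=\min_T\bigl(|T|+2\rho(T^c)\bigr).
\]
By \eqref{split} the left side is at most $|S|+\delta$. If $T=h(S)$ attains the minimum on the right, then
\begin{equation}\label{close}
\dist(A\FF^S,\FF^{h(S)})=|S|+|T|-2\dim(V\cap\FF^T)\leq\delta .
\end{equation}
The map $A$ preserves dimensions, sums and intersections. So \eqref{close} shows that $h$ preserves cardinality, union and intersection up to $O(\delta)$ points. It follows that $h$ also preserves complement and symmetric difference up to $O(\delta)$ points.

\emph{From the set function to a permutation.} Identify the subsets of $P$ with $\FF_2^P$. If a function $f:\FF_2^P\to\FF_2$ fails the identity $f(S\triangle S')=f(S)+f(S')$ for an $\eta$ fraction of the pairs, then it differs from a linear function on at most an $\eta$ fraction of the points \cite{BLR,BCHKS}. Apply this to the indicator of $j\in h(S)$, for each $j\in P$. We obtain sets $A_j\subseteq P$ such that the linear map
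\[
\ell(S)=\{j:|A_j\cap S|\text{ is odd}\}
\]
satisfies $\mathbb E\,|h(U)\triangle\ell(U)|=O(\delta)$ for a uniform random set $U$. Writing $S=U\triangle(U\triangle S)$ and averaging over $U$ gives $|h(S)\triangle\ell(S)|=O(\delta)$ for \emph{every} $S$. In particular $\ell$ preserves intersections up to $O(\delta)$ points.

The point $j$ belongs to exactly one of $\ell(S\cap S')$ and $\ell(S)\cap\ell(S')$ if and only if the bilinear form $\sum1_S(u)1_{S'}(u')$, summed over $u\neq u'$ in $A_j$, equals $1$. If $|A_j|\geq2$, then this form is nonzero, so it equals $1$ with probability at least $1/4$ for random $S,S'$. Hence $|A_j|\geq2$ for only $O(\delta)$ points $j$. If $A_j=\emptyset$, then $j\notin\ell(P)$, which also happens for only $O(\delta)$ points. Thus $A_j=\{\alpha(j)\}$ for all $j$ in a set $J$ with $|J^c|=O(\delta)$.

The set $S=\alpha(J)^c$ satisfies $\ell(S)\subseteq J^c$, so $|S|=O(\delta)$. Therefore there is a permutation $\pi$ with $\pi(\alpha(j))=j$ for all but $O(\delta)$ points $j$. Then $|\ell(S)\triangle\pi S|=O(\delta)$ for every $S$, and \eqref{close} gives $\dist(A\FF^S,\FF^{\pi S})=O(\delta)$. Intersecting with $\FF^T$ we get $R_1(S,T)=|\pi S\cap T|+O(\delta)$, as required.
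\end{proof}

\section{Networks and the transfer theorem}\label{networks}

Fix a local problem $\theta$ on permutation systems. We transform it in four computable steps. The first step replaces it by a score on pairs of neighbors, at the price of an auxiliary labeling.

\begin{lemma}\label{pairs}
One can compute finite sets $A,Z$ and rational numbers $u_i(\alpha,\beta)$, for $1\le i\leq m$ and $\alpha,\beta\in A\times Z$, with the following property. For a permutation system $H$ and $a:P\to A$ put
\[
\val(H,a)=\max_{z:P\to Z}\ \sum_{i=1}^m\sum_{v\in P}u_i\bigl((a,z)(v),(a,z)(\pi_iv)\bigr).
\]
Then $\min_a\val(H,a)=\OPT_\theta(H)$.
\end{lemma}

\begin{proof}
Let $|t|\leq b$ and $N=|\BB|^2$. Consider labelings $a_0:P\to[N]$ and colorings $(\sigma,\tau):P\to\Sigma\times\{0,1\}$. We define a new score $t'$ at $v$. First evaluate $t$ with $\sim_v$ replaced by the relation $a_0(wv)=a_0(w'v)$. Then add $4b$ if there are $w,w'\in\BB$ with $a_0(wv)=a_0(w'v)$ and $\tau(wv)\neq\tau(w'v)$.

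If the two relations differ at $v$, then we lose at most $2b$, and a random $\tau$ gives the bonus with probability at least $1/2$. So for every $a_0$ the maximal total of $t'$ is at least $\OPT_\theta(H)$. A greedy choice of $a_0$ is injective on every set $\BB v$, and for this choice we have equality.

The score $t'$ depends only on the patterns of labels and colors along $\BB v$, and $|t'|\leq5b$. Let $A=[N]^{\BB}$ and $Z=(\Sigma\times\{0,1\})^{\BB}$. Call a function $f$ with values in $A$ or $Z$ \emph{consistent} at $(v,i)$ if $f(\pi_iv)_w=f(v)_{ws_i}$ whenever $w,ws_i\in\BB$. If $f$ has $k$ inconsistencies, then all but $2|\BB|k$ points $v$ satisfy $f(v)_w=f(wv)_1$ for all $w\in\BB$.

Define the $u_i$ so that the total score is the sum of $t'$ evaluated on the patterns $(a(v),z(v))$, plus $20b|\BB|$ for each inconsistency of $a$, minus $20b|\BB|$ for each inconsistency of $z$. For any $a$, take the consistent $z$ that comes from an optimal $(\sigma,\tau)$ for $a_0(v)=a(v)_1$. This shows $\val(H,a)\geq\OPT_\theta(H)$. Now let $a$ be the consistent labeling that comes from the greedy $a_0$. Replacing any $z$ by the consistent coloring that comes from $v\mapsto z(v)_1$ does not decrease the score. So equality holds for this $a$.
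\end{proof}

Let $\FF$ be the field of Lemma \ref{wires} and put $\Delta=\max(170,2m)$.

\begin{definition}
A \emph{network} is a graph in which the edges at each vertex carry distinct \emph{port numbers} from $[\Delta]$, and each vertex $v$ is labeled either by a subspace $C_v\leq\FF^\Delta$ or by an element $a(v)\in A$. Vertices of the second kind are called \emph{sites}, and $P$ denotes the set of sites.
\end{definition}

For $x\in\FF^{E(G)}$, let $x(v)\in\FF^\Delta$ list the values on the edges at $v$ according to their port numbers, with $0$ at unused ports. Let $K$ be the space of all $x$ such that $x(v)\in C_v$ whenever $v$ is not a site. Every network defines the linear relations
\[
R_i=\Bigl\{\bigl((x(v)_{2i-1})_{v\in P},\,(x(v)_{2i})_{v\in P}\bigr):x\in K\Bigr\},\qquad 1\leq i\leq m.
\]
For $z:P\to Z$ and $\alpha\in A\times Z$ let $S_\alpha=\{v\in P:(a,z)(v)=\alpha\}$. With $\kappa=c_0\max_i\sum_{\alpha,\beta}|u_i(\alpha,\beta)|$ we define
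\begin{equation}\label{Phi}
\Phi(G)=\max_{z:P\to Z}\ \sum_{i,\alpha,\beta}u_i(\alpha,\beta)R_i(S_\alpha,S_\beta)\ +\ \kappa\sum_i\delta(R_i).
\end{equation}

\begin{lemma}\label{hidden}
\emph{(a)} For every network $G$ there is a permutation system $H$ on its sites such that $\Phi(G)\geq\OPT_\theta(H)$.

\emph{(b)} If $\OPT_\theta(H)\leq-|H|$ for some nonempty $H$, then for every $g\geq3$ there is a network $G$ of girth at least $g$ with $\Phi(G)\leq-|G|/(3m+1)$.
\end{lemma}

\begin{proof}
(a) Let $\pi_i$ be the permutation that Lemma \ref{stability} gives for $R_i$. Replacing each $R_i(S_\alpha,S_\beta)$ by $|\pi_iS_\alpha\cap S_\beta|$ changes the first sum in \eqref{Phi} by at most $\kappa\sum_i\delta(R_i)$. So $\Phi(G)\geq\val(H,a)\geq\OPT_\theta(H)$.

(b) Choose $a$ with $\val(H,a)=\OPT_\theta(H)$. Take $W$ and $D$ from Lemma \ref{wires}, with girth at least $2g$. Let $I$ be a bipartite graph of girth at least $2g$ with left degrees $m|H|$ and right degrees $|D|$; a suitable finite cover of a complete bipartite graph will do.

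For each left vertex of $I$ take a copy of the points of $H$, as sites labeled by $a$. Match the edges of $I$ at this vertex with the pairs $(v,i)$. For each right vertex take a copy of $W$ with its subspaces $C_v$, and match the edges of $I$ at this vertex with $D$. Suppose that an edge of $I$ is matched with $(v,i)$ and with $e=yy'\in D$. Then we delete $e$, join $y$ to port $2i-1$ of $v$, and join $y'$ to port $2i$ of $\pi_iv$. The new edges use the ports of $e$ at $y$ and $y'$. Let $G$ be the resulting network.

Sites impose no equations. So by Lemma \ref{wires}, $R_i$ is exactly the graph of $\pi_i$ acting on all the copies of $H$. Hence all defects vanish and $\Phi(G)\leq-|P|$. There are $m|P|$ deleted edges, so the copies of $W$ have at most $3m|P|$ vertices in total. Thus $|G|\leq(3m+1)|P|$.

To bound the girth, form a graph $G^*$ from $I$ as follows. Replace each right vertex by its copy of $W$, subdivide each $e\in D$ by a midpoint, and attach the corresponding edge of $I$ to this midpoint. A cycle of $G^*$ either stays in one copy of $W$ or projects to a closed trail in $I$. So $G^*$ has girth at least $2g$.

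Consider a cycle of length $\ell$ in $G$. Each passage $y,v,y'$ through a site uses two new edges, which come from deleted edges $e$ and $e'$. If $e\neq e'$, replace the passage by the path from $y$ to $y'$ through the midpoint of $e$, the left vertex of $v$ and the midpoint of $e'$. If $e=e'$, replace it by the path through the midpoint of $e$. We get a closed non-backtracking walk in $G^*$ of length at most $2\ell$. So $\ell\geq g$. The same argument shows that $G$ has no multiple edges.
\end{proof}

The quantity $\Phi$ involves dimensions of global solution spaces, with both signs. The third step turns it into the optimum of a local problem. Here a local problem on networks may also read the labels and the port numbers.

\begin{lemma}\label{ranks}
Given a rational $\varepsilon>0$, one can compute a finite set $\Lambda$ and a local problem $\psi_0$ on networks with additional labels $b:V(G)\to\Lambda$, such that for every network $G$
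\[
\Phi(G)\ \leq\ \min_b\OPT_{\psi_0}(G,b)\ \leq\ \Phi(G)+\varepsilon|G|.
\]
\end{lemma}

\begin{proof}
Put $n=|G|\geq1$ and $E=E(G)$. Let $N_i(S,T)$ be the dimension of the subspace of $K$ on which $x(v)_{2i-1}=0$ for $v\in P\setminus S$ and $x(v)_{2i}=0$ for $v\in P\setminus T$. Then
\[
R_i(S,T)=N_i(S,T)-N_i(\emptyset,\emptyset).
\]
We record $z$, and the sets that appear in the definitions of the $m$ defects, in a single coloring $\zeta$ of the vertices with $s$ colors. Then \eqref{Phi} takes the form
\[
\Phi(G)=\max_\zeta\Bigl(\kappa m|P|+\sum_{k=1}^{k_0}c_k\dim\ker M_k(\zeta)\Bigr).
\]
Here $s$, $k_0$ and the nonzero rational numbers $c_k$ are computable from $\theta$. The matrix $M_k(\zeta)$ has a column for each edge and $\Delta$ rows for each vertex $v$, some of which may be zero. These rows are supported on the edges at $v$, and they are determined by the label, the ports and the color of $v$.

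Let $\FF'$ be an extension of $\FF$ with $Q$ elements. For each $k$, let the additional labels specify an element $b_j\in\FF'$ for each row $j$ and an element $b_e\in\FF'$ for each edge $e$. For $x\in(\FF')^E$ put
\[
f_k(x)=\begin{cases}
\#\{e:x_e=b_e\}-\#\{j:(M_kx)_j\neq0\}&\text{if }c_k>0,\\[2pt]
\#\{j:(M_kx)_j=b_j\}-|E|&\text{if }c_k<0.
\end{cases}
\]
The problem $\psi_0$ is to maximize $\kappa m|P|+\sum_k|c_k|f_k(x_k)$ over $\zeta$ and $x_1,\dots,x_{k_0}$. This is a local problem: a value on an edge is stored as the sum of two values kept at its two ports, and the score of an edge is shared by its endpoints.

Write $\nu_k=\dim\ker M_k$. For every $b$ we have $\max_xf_k(x)\geq{\rm sign}(c_k)\nu_k$. Indeed, if $c_k>0$, then a kernel vector can be prescribed on a suitable set of $\nu_k$ edges. If $c_k<0$, then we can solve the equations of $|E|-\nu_k$ independent rows. This proves the lower bound.

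For the upper bound put $\eta=\varepsilon/\sum_k|c_k|$ and choose $b$ uniformly at random. Fix $\zeta$ and $k$, and suppose that $f_k(x)>{\rm sign}(c_k)\nu_k+\eta n$ for some $x$.

If $c_k>0$, let $I$ be the set of edges with $x_e=b_e$, and let $J$ be the set of violated rows. Then $b|_I$ lies in a subspace of dimension at most $\nu_k+|J|<|I|-\eta n$, and this subspace depends only on $I$ and $J$. If $c_k<0$, let $I$ be the set of rows with $(M_kx)_j=b_j$. Then $b|_I$ lies in a subspace of dimension at most $|E|-\nu_k<|I|-\eta n$, which depends only on $I$.

In both cases the probability for fixed sets is at most $Q^{-\eta n}$, and there are at most $4^{\Delta n}$ choices for the sets. So the probability that this happens for some $\zeta$ and $k$ is at most $k_0s^n4^{\Delta n}Q^{-\eta n}$. It is less than $1$ if we choose $Q^\eta>k_0s4^\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
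Apply Lemma \ref{ranks} with $\varepsilon=1/(6m+2)$, and combine it with Lemma \ref{hidden}. Under hypothesis (a) we get $\OPT_{\psi_0}\geq0$ on all labeled networks. Under hypothesis (b) we get labeled networks $G$ of arbitrarily large girth with $\OPT_{\psi_0}(G)\leq-\varepsilon|G|$. The last step is to remove the labels and the ports.

Number the possible vertex labels, including the additional part, by $1,\dots,q$. Replace a vertex with label $\lambda$ by a path $y_0y_1\dots y_{\Delta+1}$. Attach to $y_0$ a leaf and a pendant path with $\lambda+1$ vertices, and attach two leaves to $y_{\Delta+1}$. For an edge with ports $i$ and $j$, join the vertices $y_i$ and $y_j$ of the two paths through a new vertex. For an unused port $i$, attach a leaf to $y_i$. We obtain a subcubic graph. The girth does not decrease, and the number of vertices grows by a factor of at most $C=2\Delta+q+6$.

Conversely, every subcubic graph can be decoded. Call a component of the subgraph induced by the vertices of degree $3$ a \emph{block} if it is a path $y_0\dots y_{\Delta+1}$ whose ends carry the pendant paths described above, for some $\lambda\leq q$. The blocks are the vertices of the decoded network. If inner vertices $y_i$ and $y_j$ of two different blocks have a common neighbor, we put an edge with ports $i$ and $j$. Edges that have a parallel copy are discarded. This rule is local, and it inverts the encoding.

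Let $\psi$ use the color of $y_0$ as the color of its block. It gives $y_0$ the $\psi_0$-score of the block multiplied by $C/\varepsilon$, and it gives all other vertices the score $0$. On every subcubic graph, $\OPT_\psi$ is $C/\varepsilon$ times the $\psi_0$-optimum of the decoded network. Both (a) and (b) follow.
\end{proof}

\section{Regular graphs}\label{regulargraphs}

In a regular graph of large girth, a ball contains no information at all. We will store a subcubic graph in the position of the edges that a maximum cut fails to cut.

Let $G$ be $d$-regular and let $\chi:V(G)\to\{+,-\}$. We write $U(\chi)$ for the set of monochromatic edges and $\cut(\chi)$ for the number of the other edges. For a parameter $\rho$ we define a subcubic graph $G[\chi]$. Its vertices are those edges of $U(\chi)$ that share no endpoint with another edge of $U(\chi)$. Join two of them if their distance in $G$ is at most $2\rho$, and then delete all edges at vertices with more than three neighbors.

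\begin{lemma}\label{plant}
For every $d\geq3$ there are constants $\rho$ and $C$ with the following property. For every nonempty subcubic graph $G'$ of girth at least $g\geq3$, there are a $d$-regular graph $G$ of girth at least $g$ and a coloring $\chi_0$ such that
\begin{enumerate}
\item[(i)] $G[\chi_0]$ is a disjoint union of copies of $G'$ and has at least $|G|/C$ vertices;
\item[(ii)] $\cut(\chi)\leq\cut(\chi_0)-|U(\chi)\triangle U(\chi_0)|/3$ for every $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A random cubic bipartite graph with $N$ vertices on each side is an expander with high probability, and it has girth at least $g$ with probability bounded away from zero as $N\to\infty$ (see \cite{HLW,Wo}). Subdivide each edge of such a graph twice. For all large $N$ this gives a bipartite graph $Z$ of girth at least $g$ in which every set $A$ of at most half of the vertices has at least $h|A|$ boundary edges. Here $h>0$ is an absolute constant. Color the two sides by $+$ and $-$, and add half-edges to make all degrees $d$. Each side gets $(4d-9)N$ half-edges. Fix $\rho\geq2$ with $2^\rho\geq2d/h$.

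Next we build a gadget from $G'$. Replace every vertex by a \emph{marked} edge. Replace every edge of $G'$ by a path of length $2\rho$ between endpoints of the two marked edges, using each endpoint at most twice. Raise all degrees to $d$ by hanging trees of depth $\rho$, in which every vertex has degree $d$ and each vertex of depth $\rho$ carries $d-1$ half-edges. Each hanging tree has at least $2^\rho$ half-edges. Give the color $+$ to the endpoints of the marked edges, and extend the coloring so that all other edges are bichromatic.

The gadget and a copy of it with the opposite colors have the same number $s$ of half-edges of each color. Take $(4d-9)k$ such pairs of gadgets and put $N=sk$, where $k$ is large. Join the half-edges of the gadgets bijectively to half-edges of $Z$ of the opposite color. We call the new edges \emph{plugs}. This defines a $d$-regular multigraph $G$ and a coloring $\chi_0$ for which $U(\chi_0)$ is the set of marked edges. Two marked edges are at distance $2\rho$ if they come from adjacent vertices in the same copy of $G'$, and at a larger distance otherwise. The number of vertices per marked edge is bounded in terms of $d$ and $\rho$. So (i) holds.

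To obtain large girth we use switchings, as in \cite{ES}. Choose the bijection so that the girth $\ell$ is maximal and, subject to this, the number of $\ell$-cycles is minimal. Suppose that $\ell<g$. Then some $\ell$-cycle contains a plug $xy$, with $y\in Z$. As $k$ is large, there is a plug $x'y'$ at distance more than $g$ from $xy$ such that $y'\in Z$ has the same color as $y$. Replace these plugs by $xy'$ and $x'y$. A new cycle either contains an old path between the two old plugs, or it contains old paths from $x$ to $y$ and from $x'$ to $y'$, each of length at least $\ell-1$. In both cases it is longer than $\ell$. We have destroyed an $\ell$-cycle, which is a contradiction.

It remains to prove (ii). Let $A$ be the set where $\chi\neq\chi_0$. Then $U(\chi)\triangle U(\chi_0)$ is the edge boundary $\partial A$. Replacing $\chi$ by $-\chi$ if necessary, we may assume that $A$ contains at most half of $Z$.

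To each endpoint $x$ of a marked edge we assign two \emph{branches}, starting with two different unmarked edges at $x$. If such an edge starts a hanging tree, the branch is this tree with its plugs. If it starts a path, the branch is this edge together with one tree hanging at its other end and the plugs of that tree. All branches are connected and pairwise edge-disjoint, and they contain no marked edges and no edges of $Z$.

Consider a marked edge in $\partial A$ and its endpoint $x\in A$. There are two cases.
\begin{itemize}
\item Both branches of $x$ contain an edge of $\partial A$.
\item One of the branches lies in $A$, and so at least $2^\rho$ of its plugs end in $A\cap Z$.
\end{itemize}
The second case occurs at most $d|A\cap Z|/2^\rho\leq h|A\cap Z|/2$ times. This is at most half the number of edges of $Z$ in $\partial A$. So if $\partial A$ has $a$ marked and $b$ unmarked edges, then $a\leq b/2$. Hence $\cut(\chi_0)-\cut(\chi)=b-a\geq(a+b)/3$.
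\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $\psi$ be the problem of Theorem \ref{subcubic}, and identify its colors with a cyclic group $\Sigma$. A coloring for $\varphi$ is a pair $(\chi,\sigma):V(G)\to\{+,-\}\times\Sigma$. We color each vertex $xy$ of $G[\chi]$ by $\sigma(x)+\sigma(y)$. These edges are pairwise disjoint, so every coloring of $G[\chi]$ arises in this way. Let $\Psi(\chi,\sigma)$ be the total $\psi$-score of this coloring.

The function $\Psi$ is a sum of bounded local terms, and it depends on $\chi$ only through $U(\chi)$. So we can compute a constant $C'>0$ such that
\[
|\Psi(\chi,\sigma)-\Psi(\chi',\sigma)|\leq C'\,|U(\chi)\triangle U(\chi')|.
\]
Let $\varphi$ be the local problem with total score $\cut(\chi)+\Psi(\chi,\sigma)/(3C')$.

Suppose that $M$ does not halt, and let $\chi$ be a maximum cut of $G$. Since $G[\chi]$ is subcubic, there is a $\sigma$ with $\Psi(\chi,\sigma)\geq0$. This proves (a).

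Suppose that $M$ halts. Take a subcubic graph $G'$ of girth at least $g$ with $\OPT_\psi(G')\leq-|G'|$, and apply Lemma \ref{plant}. By (ii) and then by (i), every $(\chi,\sigma)$ satisfies
\[
\cut(\chi)+\frac{\Psi(\chi,\sigma)}{3C'}\ \leq\ \cut(\chi_0)+\frac{\Psi(\chi_0,\sigma)}{3C'}\ \leq\ \maxcut(G)-\frac{|G|}{3CC'}.
\]
This proves (b) with $c=1/(3CC')$.
\end{proof}

\section{Graphings and limits of large-girth graphs}

We finish by restating Theorem \ref{regular} in the language of \cite{HLS}. For a $d$-regular graph $G$, let $Q_{r,k}(G)$ be the set of distributions of the colored $r$-ball around a uniform random vertex, as the coloring runs through all $k$-colorings of $G$. The family $(Q_{r,k}(G))_{r,k}$ is a point of a compact space $\mathcal Q$. This space is the product over $r,k$ of the spaces of nonempty closed subsets of the relevant simplices, each with the Hausdorff metric. Convergence in $\mathcal Q$ is local-global convergence.

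Let $\mathcal L_d\subseteq\mathcal Q$ be the set of limits of $d$-regular graphs with girth tending to infinity. By \cite{HLS} each of its points is represented by a graphing, and almost all components of this graphing are $d$-regular trees.

A \emph{basic open set} in $\mathcal Q$ restricts finitely many coordinates to open balls of rational radius, centered at finite sets of rational points. An \emph{effective list of constraints} is a recursively enumerable family of basic open sets, all of which are declared forbidden. For example, the requirement that the statistics of all local algorithms be attainable can be written as such a list.

\begin{corollary}
For $d\geq3$, the set $\mathcal L_d$ is not described by any effective list of constraints.
\end{corollary}

\begin{proof}
Given $M$, take $\varphi$ and $c$ from Theorem \ref{regular}. The quantity $(\OPT_\varphi(G)-\maxcut(G))/|G|$ extends to a computable continuous function $f$ on $\mathcal Q$. The machine $M$ does not halt if and only if $f>-c$ on $\mathcal L_d$. Suppose that an effective list describes $\mathcal L_d$. By compactness, $f>-c$ on $\mathcal L_d$ if and only if $\{f>-c\}$ and finitely many sets of the list cover $\mathcal Q$. When such a finite cover exists, it can be found and verified using a sufficiently fine net of $\mathcal Q$. So the non-halting machines would be recursively enumerable, which is false.
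\end{proof}

Applying Theorem \ref{regular} to a machine that searches for a contradiction in set theory, and using G\"odel's second incompleteness theorem, we also obtain the following.

\begin{corollary}
Let $d\geq3$ and assume that ZFC is consistent. There are a local problem $\varphi$ and a rational $c>0$ such that $\OPT_\varphi(G)\geq\maxcut(G)$ for every $d$-regular graph $G$, but ZFC does not prove that $\OPT_\varphi(G)>\maxcut(G)-c|G|$ for all $d$-regular graphs of sufficiently large girth.
\end{corollary}

Two natural strengthenings remain open. First, for regular graphs our theorem compares two parameters, while Theorem \ref{subcubic} uses the freedom to vary the degrees. We do not know whether the large-girth optimum of a single local problem is uncomputable on $d$-regular graphs. Second, the graphs of Lemma \ref{plant} are close to bipartite. We do not know whether Theorem \ref{regular} has an analogue for non-bipartite Ramanujan graphs, whose limits obey the correlation decay of \cite{BSV}.

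\end{document}
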